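# Proof of the Superfluid Transition in the Generalized Crossover at Large Negative Effective Range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two-component fermions at a narrow Feshbach resonance have a superfluid phase at nonzero temperature, and we locate its boundary as the effective range $r_{\rm e}$ tends to $-\infty$. The result concerns the exact Gibbs state of the three-dimensional two-channel model with a lattice cutoff, at fixed density, with the thermodynamic limit taken first. Off-diagonal long-range order is present below the condensation temperature $T_0$ of the ideal atom–molecule mixture and absent above it. For any fixed scattering length, $T_0\to0.204T_{\rm F}$ at low filling, so the Nozières–Schmitt-Rink prediction is asymptotically exact. We also obtain the limiting condensate density and the leading correction to the Thouless relation for the chemical potential.

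---

Attractive fermions pass from Cooper pairing to molecular Bose–Einstein condensation as the scattering length $a$ is varied. The usual tool for following the critical temperature $T_{\rm c}$ is the Nozières–Schmitt-Rink (NSR) approximation [1,2]. Tajima used it to predict a second crossover, driven by the effective range $r_{\rm e}$ [3]. At its molecular end, $r_{\rm e}\to-\infty$, the predicted $T_{\rm c}$ is $0.204T_{\rm F}$ whatever the value of $a$. Ideal-mixture behavior in this limit is also found in perturbative, renormalization-group and $T$-matrix studies of narrow resonances [4–6].

These calculations locate an instability of an approximate normal state. They do not control the long-wavelength fluctuations that decide whether the gas orders, and exact results on that question are scarce. Reflection positivity [7] is unavailable at general filling. Pairing order at positive temperature was recently obtained for the strongly attractive half-filled Hubbard model in four or more dimensions, with three dimensions left open [8]. Condensation of the dilute hard-sphere Bose gas was proved at a small positive temperature, without locating the transition [9]. One is therefore led to ask: *does the resonant Fermi gas really order, and does it do so at the predicted temperature?*

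In this Letter we answer both questions affirmatively at large negative $r_{\rm e}$, without omitting any class of diagrams. We reduce the gas exactly to a classical field, show that its coarse-grained amplitude is very rarely small, and then prove that its phase is coherent. The last step averages over random paths with few intersections. That idea comes from Refs. [10–13] and also underlies Ref. [9].

We regularize the two-channel model [2,3,14] on a periodic cubic lattice of $L^3$ sites with unit spacing:

$$
H=\sum_{\mathbf k,\,\varsigma=\uparrow,\downarrow}\xi_{\mathbf k}c^\dagger_{\mathbf k\varsigma}c_{\mathbf k\varsigma}
+\sum_{\mathbf q}\Big(\frac{\varepsilon_{\mathbf q}}2+\nu-2\mu\Big)b^\dagger_{\mathbf q}b_{\mathbf q}
+g\sum_x(b_x^\dagger P_x+{\rm H.c.}).\tag{1}
$$

Here $P_x=c_{x\downarrow}c_{x\uparrow}$, $\varepsilon_{\mathbf k}=m^{-1}\sum_i(1-\cos k_i)$ and $\xi_{\mathbf k}=\varepsilon_{\mathbf k}-\mu$. With $\int_{\mathbf k}$ denoting the Brillouin-zone average, the two-body $T$-matrix gives

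$$
\frac m{4\pi a}=\int_{\mathbf k}\frac1{2\varepsilon_{\mathbf k}}-\frac\nu{g^2},\qquad
r_{\rm e}=-\frac{8\pi}{m^2g^2}+O(1).\tag{2}
$$

We let $g\to0$ with $\nu\to\nu_0$. Any fixed $1/a$ corresponds to $\nu_0=0$, and in general $\nu_0=\lim 2/(mar_{\rm e})$.

The total density $n=n_{\rm F}+2n_{\rm B}$ increases continuously from $0$ to $\infty$ as $\mu$ increases to $\nu/2$. We fix $n$ and choose $\mu$ accordingly. The ideal mixture saturates at

$$
n_{\rm c}(T)=2\int_{\mathbf k}\left[\frac1{e^{(\varepsilon_{\mathbf k}-\nu_0/2)/T}+1}+\frac1{e^{\varepsilon_{\mathbf k}/2T}-1}\right].\tag{3}
$$

Write $G(k)=(\xi_{\mathbf k}-i\omega)^{-1}$ and $\sum_k=T\sum_\omega\int_{\mathbf k}$, and likewise for a bosonic $q=(\mathbf q,\Omega)$. Define

$$
\chi=\sum_k|G(k)|^2,\quad u=\sum_k|G(k)|^4,\quad
\sigma=-2\sum_{k,q}\frac{G(k)^2G(-k)G(q-k)}{\varepsilon_{\mathbf q}/2-i\Omega},\tag{4}
$$

where $u$ and $\sigma$ are evaluated at $\mu=\nu_0/2$. Let $N_0=\langle b^\dagger_{\mathbf q=0}b_{\mathbf q=0}\rangle$.

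**Theorem.** *Fix $m,n,T>0$ and $\nu_0$.*

*(i) If $n<n_{\rm c}(T)$, then for all sufficiently small $g$, $N_0$ stays bounded as $L\to\infty$.*

*(ii) If $n>n_{\rm c}(T)$, put $n_0=[n-n_{\rm c}(T)]/2$. Then*

$$
\lim_{g\to0}\ \limsup_{L\to\infty}\left|N_0/L^3-n_0\right|=0.\tag{5}
$$

*The fermions also order: for some $c>0$ and all small $g$, $\liminf_LL^{-6}\sum_{x,y}\langle P_x^\dagger P_y\rangle\ge cg^2$. In the same order of limits,*

$$
\nu-2\mu=g^2\chi+g^4(\sigma-un_0)+o(g^4).\tag{6}
$$

*The statements are uniform on compact sets of parameters with $n\ne n_{\rm c}(T)$.*

For $\nu_0=0$, the equation $n_{\rm c}(T_0)=n$ has a unique solution. In any compact interval of positive temperatures, every boundary between the ordered and normal phases therefore tends to $T_0$. At low filling Eq. (3) gives

$$
\frac{T_0}{T_{\rm F}}\to\left[\frac8{3\sqrt\pi\,(2+3\sqrt2)\,\zeta(3/2)}\right]^{2/3}\simeq0.204,\qquad
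\frac{2n_0}n\to1-\Big(\frac T{T_0}\Big)^{3/2}.\tag{7}
$$

The first term of Eq. (6) is the Thouless criterion used in Ref. [3]. The coefficient $\sigma$ is a Popov-type correction [15], which that criterion omits. At every fixed $T<T_0$ the gas lies within a relative distance $O(g^2)$ of the Thouless condition. The proof must therefore resolve the repulsion $ug^4$ that the Pauli principle induces between molecules.

From now on we set $T=1$ and $\delta=\nu-2\mu>0$. The positive constants $c,C$ are independent of $g$, $L$ and position. All estimates hold for small $g$ and $L\ge L_0(g)$.

The first step is an exact reduction to the zero Matsubara mode of the molecules. Let $E$ be the operator with symbol $\varepsilon_{\mathbf q}/2$. For $0<\tau<1$, the free molecular propagator is

$$
D(\tau)=\sum_{j\ge0}e^{-(\tau+j)(E+\delta)}=D_0+D'(\tau),\qquad D_0=(E+\delta)^{-1}.\tag{8}
$$

The function $e^{-\tau z}/(1-e^{-z})-1/z$ is analytic for $|{\rm Im}\,z|<2\pi$. Hence $|D'(x,\tau)|\le Ce^{-c|x|}$ for bounded $\delta$.

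For a kernel $\mathcal D$ and a static complex field $\Delta$, define the free-fermion average

$$
W_{\mathcal D}(\Delta)=\Big\langle {\rm T}_\tau\exp\Big[\int(\Delta P^\dagger+\bar\Delta P)+g^2\iint P^\dagger\mathcal DP\Big]\Big\rangle_0,\tag{9}
$$

where the integrals include sums over sites. Because the two spins contribute equally, every nonzero time-ordered average of $P$'s and $P^\dagger$'s is the square of a real determinant. It is at most $1$ by Hölder's inequality for traces. The series (9) thus converges absolutely, and *its Taylor coefficients in $\Delta,\bar\Delta$ are nonnegative whenever $\mathcal D\ge0$ pointwise.*

By Wick's theorem, the partition function divided by its value at $g=0$ is $W_D(0)\ge1$. This equals the average of $W_{D'}(g\phi)$ over a complex Gaussian field $\phi$ of covariance $D_0$.

We claim that $W_{D'}=e^V$ with $V=V_0+g^2V_1$ real, where $V_0=\ln W_{\mathcal D=0}$. Moreover, for some $\alpha>0$ and *all* $\Delta$,

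$$
|\partial_x\partial_{y_1}\cdots\partial_{y_k}V_i(\Delta)|\le C\prod_{j=1}^ke^{-2\alpha|x-y_j|}\qquad(i=0,1;\ 0\le k\le4).\tag{10}
$$

Each $\partial$ is a derivative with respect to $\Delta$ or $\bar\Delta$ at the indicated site.

To see this, include $\Delta$ in the free Hamiltonian. A particle–hole transformation of one spin gives a self-adjoint one-particle operator $H_\Delta$. Since $\Delta$ acts on site, conjugation by $e^{c|x-y|}$ changes $H_\Delta$ by at most $\pi/2$ in norm, with $c$ independent of $\Delta$. At fermionic frequencies it follows that $|(H_\Delta-i\omega)^{-1}(x,y)|\le2|\omega|^{-1}e^{-c|x-y|}$. Parseval's identity then bounds the propagator by $\int_0^1|G_\Delta(x,y,\tau)|d\tau\le Ce^{-c|x-y|}$.

We now use two published facts:

- A truncated fermionic expectation is a sum over spanning trees. Each term is a product of propagators on the tree, times an average of determinants of the remaining propagators with positive-semidefinite interpolation weights [16].
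- Such a determinant of size $j$ is at most $4^j$, for every self-adjoint one-particle Hamiltonian [17].

At order $g^{2N}$, a derivative of $V$ is $1/N!$ times a truncated expectation of $N$ vertices $P^\dagger D'P$ and $k+1$ vertices at prescribed sites. There are at most $C^{N+1}N!$ trees, and each joins those sites by exponentially decaying lines. The term is therefore at most $C(Cg^2)^N\prod_je^{-2\alpha|x-y_j|}$, which proves Eq. (10). Hermitian conjugation combined with $\tau\to1-\tau$ shows that each order of $V$ is real.

We obtain a probability measure proportional to $e^{-S}$, with expectation $\mathbb E$, where

$$
S(\phi)=(\phi,(E+\delta)\phi)-V(g\phi).\tag{11}
$$

Let $X(x,\tau)=\langle P_x(\tau)P_0^\dagger\rangle\in[0,1]$ be the exact pair correlation, and $X_0$ its time average. The exact molecular propagator is $D+g^2DXD$. Gaussian integration by parts identifies its zero-frequency part as

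$$
\mathbb E\,\phi_x\bar\phi_y=(D_0+g^2D_0X_0D_0)(x-y).\tag{12}
$$

The remainder is $D'+g^2D'XD'$. Put $\phi_{\rm av}=L^{-3}\sum_x\phi_x$. Equation (12) gives $g^2\sum_xX_0(x)=\delta^2L^3\mathbb E|\phi_{\rm av}|^2-\delta$, and therefore

$$
n_{\rm B}=\mathbb E|\phi_x|^2+D'(0,1^-)+O(g^2),\qquad
N_0=[1+O(\delta^2)]L^3\,\mathbb E|\phi_{\rm av}|^2+O(1).\tag{13}
$$

The fermion density is controlled by entropy. Since $W_D(0)\ge1$, the relative entropy of the Gibbs state with respect to the state at $g=0$ is at most $2gL^3\sqrt{n_{\rm B}}$. The entropy inequality, applied to the free Bernoulli occupations, gives $t|n_{\rm F}-n_{\rm F}^{\rm free}|\le2g\sqrt{n_{\rm B}}+t^2/4$ for all $t>0$. Thus $n_{\rm F}=n_{\rm F}^{\rm free}+O(\sqrt g)$ whenever $n_{\rm B}$ is bounded.

Part (i) follows. At fixed $\delta>0$ the density converges to that of the ideal mixture, which decreases from $n_{\rm c}$ to $0$ as $\delta$ increases. If $n<n_{\rm c}$, monotonicity in $\mu$ confines the actual $\delta$ to an interval $[c,C]$. By Eq. (10), $S$ is then uniformly convex for small $g$. The Brascamp–Lieb variance inequality [18] gives $L^3\mathbb E|\phi_{\rm av}|^2\le C$, so $N_0\le C$.

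For part (ii), the second step is to isolate the relevant scales and introduce block variables. Let $F_i=\partial V_i/\partial\bar\Delta$. For constant $\Delta$,

$$
F_0=\hat\chi(|\Delta|^2)\Delta,\qquad \hat\chi(y)=L^{-3}\sum_{\mathbf k,\omega}(\omega^2+\xi_{\mathbf k}^2+y)^{-1},
$$

and $\hat\chi(0)-\hat\chi(y)\ge c\min(y,1)$. Parametrize $\mu$ by

$$
\delta=g^2\hat\chi(0)-sg^4,\qquad|s|\le s_0:=|\sigma|+2un_0+1 .
$$

In this window $s$ increases with $\mu$, $\delta$ is of order $g^2$, and $\mu\to\nu_0/2$. We show below that the window contains the prescribed density.

Write $F_0=\Pi\Delta-\mathcal N(\Delta)$, where $\Pi(x)=\int_0^1G(x,\tau)^2d\tau\ge0$ is the free bubble. Then

$$
\frac{\partial S}{\partial\bar\phi}=K\phi-g^4J,\qquad K=E+g^2[\hat\chi(0)-\Pi],\qquad
J=s\phi+\frac{F_1(g\phi)}g-\frac{\mathcal N(g\phi)}{g^3}.\tag{14}
$$

Both $-E$ and $-K$ generate symmetric random walks with exponentially decaying jump rates. A shift of the momentum contour gives the usual bounds $|\nabla^jp_t(x)|\le C(1+t)^{-(3+j)/2}e^{-c|x|/\sqrt{1+t}}$, $j=0,1$, for their heat kernels on $\mathbb Z^3$. We periodize these on the torus. For $R_\lambda=(K+\lambda g^4)^{-1}$ with $\lambda\ge1$, integration gives

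$$
0\le R_\lambda(x)\le\frac C{(1+|x|)(1+g^2|x|)^4},\qquad
\|\nabla R_\lambda\|_{\ell^1}\le\frac C{g^2},\qquad\|\nabla D_0\|_{\ell^1}\le\frac Cg.\tag{15}
$$

Likewise $D_0(x)\le C/(1+|x|)$.

Divide the torus into blocks $B$ of side $\ell=L/\lfloor gL\rfloor\simeq1/g$, with centers $x_B$. Attach five labels $b=(B,i)$ to each block; the extra copies will control accidental zeros of the block field. Let $\mathcal A$ be the adjacency matrix that joins all labels of neighboring blocks. Choose a smooth nonzero bump $f_0\ge0$ supported in $|x|<1/4$, and set

$$
A_{xb}=\ell^{-1/2}f_0\big((x-x_B)/\ell\big),\qquad\Gamma=\gamma(1-\gamma\mathcal A)^{-1}.\tag{16}
$$

For small $\gamma$ we have $0\le\Gamma_{bb'}\le2\gamma(30\gamma)^{{\rm dist}(B,B')}$. Also $|(E+\delta)A|\le C\ell^{-5/2}$, so $A^{\sf T}(E+\delta)A$ is bounded. Keeping the times of order $\ell(\ell+|x|)$ in Eq. (8) and using the Gaussian lower bound on the heat kernel gives $D(x,\tau)\ge c\ell^{-1}e^{-C|x|/\ell}$. A small fixed $\gamma$ therefore ensures two inequalities: $A\Gamma A^{\sf T}\le D_0/2$ as operators, and $A\Gamma A^{\sf T}\le D$ pointwise.

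The operator inequality lets us write the Gaussian field as $\phi=\phi'+A\eta$, where $\phi'$ and $\eta$ are independent and $\eta$ has covariance $\Gamma$. Weight their joint law by $e^{V(g\phi)}$. The marginal density of $\eta$ is then proportional to

$$
\exp\Big[-\sum_b\frac{|\eta_b|^2}\gamma+2\sum_{\langle bb'\rangle}{\rm Re}\,\bar\eta_b\eta_{b'}\Big]\;W_{D-A\Gamma A^{\sf T}}(gA\eta).\tag{17}
$$

By the pointwise inequality, the last factor has nonnegative Taylor coefficients.

Given $\phi$, the field $\eta$ is still Gaussian. Its mean is $M\phi$ with $M=\Gamma A^{\sf T}(E+\delta)$, and its covariance is $\Gamma_1=\Gamma-MA\Gamma\ge\Gamma/2$. The absolute row sums of $\Gamma_1$ are bounded, and

$$
|M_{bx}|\le C\ell^{-5/2}e^{-|x-x_B|/\ell},\qquad\sum_xM_{bx}=\kappa_B\sqrt\ell,\quad c\le\kappa_B\le C.\tag{18}
$$

Call a set $\mathcal S$ of blocks *thin* if it has at most ten blocks in each plane perpendicular to some coordinate axis. To estimate the probability that $\eta$ is small on a thin set, we multiply the measure by

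$$
\exp\Big(-h\sum_{B\in\mathcal S}\sum_i|\eta_{B,i}|^2\Big),\qquad0\le h\le\sqrt g,
$$

and denote the normalized expectation by $\mathbb E_h$. Integrating out $\eta$ adds $(\phi,Q\phi)$ to $S$, where $Q=hM^{\sf T}1_{\mathcal S}(1+h\Gamma_11_{\mathcal S})^{-1}M\ge0$. Equations (15) and (18), summed plane by plane, give

$$
Q_x:=\sum_y|Q_{xy}|\le Chg^2\sum_{B\in\mathcal S}e^{-|x-x_B|/\ell},\qquad
\sum_yR_1(x-y)Q_y\le Ch\ln\frac1g\to0 .\tag{19}
$$

Below, $O(\cdot)$ and $o(1)$ for random variables refer to every fixed $L^p$ norm, $p<\infty$. They are uniform in the sites, $s$, $h$ and $\mathcal S$. We write $\|\phi\|_p=\max_x\|\phi_x\|_{L^p}$ and $[\phi]_x=\sum_ye^{-\alpha|x-y|}|\phi_y|$.

The third step splits $\phi$ into Gaussian fluctuations and a bounded, slowly varying field. We borrow this splitting and the accompanying maximum principle from stochastic quantization [19]. Realize $\phi$ as the stationary solution of

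$$
d\phi=-(\partial S/\partial\bar\phi+Q\phi)\,dt+d\mathcal B,
$$

where the $\mathcal B_x$ are independent complex Brownian motions with $|d\mathcal B_x|^2=2dt$. The drift is globally Lipschitz. With the same noise, let $Z^0$ and $Z$ be the stationary Gaussian solutions with drifts $-(E+\delta)Z^0$ and $-(K+g^4)Z$. Their covariances are $D_0$ and $R_1$.

Duhamel's formula expresses $\phi-Z^0$ through the force $g\,\partial V/\partial\bar\Delta-Q\phi$, whose first term is bounded by $Cg$. Hence $\|\phi\|_p\le C_p/g+Ch\|\phi\|_p$, so that $\phi=O(1/g)$. The last bound in Eq. (15) then gives $|\nabla(\phi-Z^0)|\le C+O(h)$. Consequently

$$
Y_x:=1+|Z_x|+[\phi-\phi_x]_x\le C(1+|Z_x|+[Z^0]_x)+o(1).\tag{20}
$$

The field $v=\phi-Z$ obeys

$$
(\partial_t+K)v=g^4(J+Z)-Q\phi.\tag{21}
$$

Phase invariance and Eq. (10) imply $|F_{1,x}|\le C[\Delta]_x$ and $|\partial_y\mathcal N_x|\le Ce^{-\alpha|x-y|}\min([\Delta]_x^2,1)$. Comparing $\phi$ with the constant field $v_x$, we find

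$$
{\rm Re}\,\frac{\bar v_x}{|v_x|}(J+Z)_x\le C(|v_x|+Y_x)-c|v_x|\min(|v_x|^2,g^{-2})+CY_x\min(|v_x|^2+Y_x^2,g^{-2}).
$$

If $|v_x|$ exceeds a large constant times $Y_x$, the right side is at most $-|v_x|$. Otherwise it is at most $CY_x^3$. The off-diagonal elements of $K$ are nonpositive, so

$$
(\partial_t+K+g^4)|v|\le Cg^4Y^3+|Q\phi|.\tag{22}
$$

Integrate this inequality and use Eqs. (19) and (20). The result is $\|v\|_p\le C_p+o(1)\|\phi\|_p$. Thus $\phi$, $v$ and $J$ are all $O(1)$.

A sharper bound also follows. By Eq. (20), $Y^3$ is at most a quasilocal quartic polynomial in $Z$ and $Z^0$, plus $o(1)$. The covariances of these fields decay as $1/|x|$. By Wick's theorem, the average of this polynomial against $e^{-tK}$ equals its mean up to $o(1)$ when $t\ge1/g$. Shorter times contribute $o(1)$ to the integral of Eq. (22). This proves the first of the following estimates, with a deterministic constant $C_1$. The second follows from Eq. (21) and the heat-kernel gradient bound:

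$$
|v_x|\le C_1+o(1),\qquad v_x-v_y=O(g^2|x-y|)+o(1).\tag{23}
$$

We can now average over $Z$. Write $\doteq$ for equality up to $o(1)$ after averaging over a cube of side $\lceil\ell\rceil$. On such a cube $v$ is constant up to $o(1)$. By Eq. (10), $J$ equals its linear terms plus the cubic term of $-g^{-3}\mathcal N(g\phi)$, up to $O(g)$. The corresponding expansion holds for its first derivatives.

Insert $\phi=v+Z$. Each monomial in $v$ multiplies a quasilocal polynomial in $Z$, whose cube average has variance $O(1/\ell)$. With $\tilde s=s+\sigma$, this yields

$$
J\doteq(\tilde s-u|v|^2)v,\quad
\sum_y\frac{\partial J_x}{\partial\phi_y}\doteq\tilde s-2u|v_x|^2,\quad
\phi\doteq v,\quad|\phi|^2\doteq|v|^2+R_1(0).\tag{24}
$$

The coefficients come from the quartic fermion loop $-\frac12{\rm Tr}(G\Delta G^{\sf T}\bar\Delta)^2$. Four constant legs give $-u|\Delta|^4/2$. Two constant legs and two legs of momentum $q$ give the coefficient $-2\sum_kG(k)^2G(-k)G(q-k)$. The latter two legs are contracted with $D'$ in the leading term of $F_1$, and with $R_1$ in the average over $Z$. The sum tends to $\sigma$ by dominated convergence.

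Equation (24) also holds against any weight with bounded $\ell^1$ norm whose gradient has $\ell^1$ norm $O(g^2)$. Furthermore, $MZ=O(1)$ by Eqs. (15) and (18), and the tilt changes the conditional mean of $\eta$ by $O(h\sqrt\ell)$. For $x\in B$ we therefore have

$$
\eta_{B,i}=\kappa_B\sqrt\ell\,[v_x+o(1)].\tag{25}
$$

The fourth step relates $s$ to the density. Let $f$ be a real smooth bump of radius $r/g^2$, with $r\ge1$ and $\sum f_x^2=1$. Put $\partial_f=\sum f_x\partial/\partial\phi_x$. For the tilted action $S_h$, integration by parts gives $\mathbb E_h\,\partial_f\bar\partial_fS_h=\mathbb E_h|\partial_fS_h|^2\ge0$. We have $(f,Kf)\le Cg^4/r^2$ and, by Eq. (19), $(f,Qf)\le Chg^4$. Equation (24) then implies

$$
2u\sum_xf_x^2\,\mathbb E_h|v_x|^2\ge\tilde s-C/r^2-o(1).\tag{26}
$$

At $h=0$ the pair $(\phi,Z)$ is translation invariant. Stationarity of $\mathbb E|v_x|^2$ under Eq. (21), together with $K\ge0$, gives

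$$
\mathbb E\big[(\tilde s-u|v_x|^2)|v_x|^2\big]\ge-o(1).\tag{27}
$$

By Eqs. (13) and (24) and the estimate for $n_{\rm F}$, the density is

$$
n(s)=n_{\rm c}+2\,\mathbb E|v_x|^2+o(1).\tag{28}
$$

At $s=-s_0$, Eq. (27) forces $v=o(1)$, so $n(-s_0)<n$. At $s=s_0$, Eq. (26) with large $r$ gives $n(s_0)>n$. The prescribed density is thus attained inside the window, and we fix $s$ at that value. Equations (27) and (28) now show that $\tilde s\ge un_0-o(1)$.

The fifth step shows that the amplitude cannot be small at any prescribed site, even with the tilt. At fixed moduli, both factors of Eq. (17) have nonnegative Fourier coefficients in the phases. Hence $\mathbb E_h[\Phi(|\eta_b|)\eta_b\bar\eta_{b'}]\ge0$ for every bounded $\Phi\ge0$. By Eq. (25), for bounded Lipschitz $\Phi\ge0$,

$$
{\rm Re}\,\mathbb E_h\big[\Phi(|v_x|)\,v_x\bar v_y\big]\ge-o(1).\tag{29}
$$

Fix a site $x_0$. By Eq. (26) with a large fixed $r$, some $y$ within distance $r/g^2$ of $x_0$ has $\mathbb E_h|v_y|^2\ge c$. Put $w(x)={\rm Re}\,\mathbb E_h v_x\bar v_y$. Equation (29) gives $w\ge-o(1)$ everywhere. Equation (23) gives $w\ge c/2$ on a ball of radius $c'/g^2$ about $y$.

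Let $\psi=v_y+o(1)$ be the cube average of $\phi$ about $y$. Integration by parts gives $\mathbb E_h[\bar\psi\,\partial S_h/\partial\bar\phi_x]=\partial\bar\psi/\partial\bar\phi_x\ge0$. Apply $R_\lambda$ to this inequality, average over a cube about $x_0$, and use Eqs. (19) and (24):

$$
w(x_0)\ge\sum_xg^4R_\lambda(x_0-x)\,{\rm Re}\,\mathbb E_h\big[(\lambda+\tilde s-u|v_x|^2)v_x\bar v_y\big]-o(1).\tag{30}
$$

Choose $\lambda=1+uC_1^2$. By Eq. (23), $\lambda-1+\tilde s-u|v_x|^2$ equals its positive part up to $o(1)$. By Eq. (29), the expectation in Eq. (30) is then at least $w(x)-o(1)$.

The kernel $g^4R_\lambda$ has total mass at most $1$. By the central limit theorem for times between $g^{-4}$ and $2g^{-4}$, it gives mass at least $c$ to the ball about $y$. Thus $w(x_0)\ge c$, and Cauchy–Schwarz gives $\mathbb E_h|v_{x_0}|^2\ge c$.

It follows that $\mathbb E_h\sum_i|\eta_{B,i}|^2\ge c_1\ell$ for every block, every thin $\mathcal S$ and every $h\le\sqrt g$. Integrating the logarithmic derivative in $h$ gives

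$$
\mathbb E\exp\Big(-\sqrt g\sum_{B\in\mathcal S}\sum_i|\eta_{B,i}|^2\Big)\le e^{-c_1\sqrt g\,\ell|\mathcal S|}.
$$

From here on $h=0$. Let $\rho_B=\max_i|\eta_{B,i}|$, and call $B$ *weak* if $\rho_B^2<c_1\ell/10$. For thin $\mathcal S$,

$$
{\rm Prob}(\text{all }B\in\mathcal S\text{ are weak})\le e^{-c|\mathcal S|/\sqrt g},\qquad
\mathbb E\prod_{B\in\mathcal S}(1+\rho_B^{-8})\le C^{|\mathcal S|}.\tag{31}
$$

The first bound is Markov's inequality. For the second, condition on $\phi$. Since $\Gamma_1\ge c$, any $k$ components of $\eta$ have joint density at most $C^k$, and $\rho^{-8}$ is integrable at the origin of $\mathbb C^5$.

The sixth step proves phase coherence. Condition on all moduli $|\eta_b|$. By Eq. (17), the phases $\vartheta_b$ have the weight of an XY model with couplings $\beta_{bb'}=2|\eta_b\eta_{b'}|$, multiplied by $\sum_q\Psi_qe^{iq\cdot\vartheta}$. Here $q$ runs over integer charge configurations, and $\Psi_q\ge0$. The XY integral with charges $q$ is a sum over integer flows $j$:

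$$
z(q)=\sum_{{\rm div}\,j=q}\mathcal W(j),\qquad \mathcal W(j)=\prod_eI_{j_e}(\beta_e),
$$

where $I_k=I_{-k}>0$ is the modified Bessel function. For $k\ge0$ it is known [20] that

$$
\frac\beta{k+1+\sqrt{\beta^2+(k+1)^2}}\le\frac{I_{k+1}(\beta)}{I_k(\beta)}\le\frac\beta{k+\sqrt{\beta^2+k^2}} .
$$

These bounds imply $1\le I_k^2/(I_{k-1}I_{k+1})\le(1+2/\beta)^2$ for every integer $k$.

In each block select the label of largest modulus, and call its phase $\vartheta_B$. A self-avoiding path $\pi$ of blocks from $B_1$ to $B_2$ defines a unit flow through the selected labels, with a divergence $d$ that does not depend on the path. For two such paths,

$$
\frac{\mathcal W(j-\pi)\,\mathcal W(j-\pi')}{\mathcal W(j)}\le\mathcal W(j-\pi-\pi')\prod_{B\in\pi\cap\pi'}(1+\rho_B^{-1})^4.\tag{32}
$$

Indeed, the Bessel factors on the two sides agree on every edge that is not shared. A shared edge costs at most $(1+2/\beta_e)^2\le(1+\rho_B^{-1})^2(1+\rho_{B'}^{-1})^2$, and each block belongs to at most two shared edges.

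Let $\pi,\pi'$ be independent samples of any path distribution, and let $\mathcal M$ be the average of the product in Eq. (32). Write $z(q)=\sum_{{\rm div}\,j=q+d}\mathbb E_\pi\mathcal W(j-\pi)$. Cauchy–Schwarz with weight $\mathcal W(j)$ gives

$$
z(q)^2\le\mathcal M\,z(q+d)\,z(q-d).
$$

Hence $[z(q+d)+z(q-d)]/2\ge\mathcal M^{-1/2}z(q)$. Summing against $\Psi_q\ge0$ bounds the conditional mean of $\cos(\vartheta_{B_1}-\vartheta_{B_2})$ below by $\mathcal M^{-1/2}$. That such a factor cannot reduce XY correlations is familiar from Ginibre's inequality [21]. Averaging over the moduli and using Jensen's inequality, we obtain

$$
\mathbb E\cos(\vartheta_{B_1}-\vartheta_{B_2})\ge(\mathbb E\mathcal M)^{-1/2}.\tag{33}
$$

For the paths we adapt the multiscale construction of Ref. [11]. Suppose that $B_2$ lies $N$ blocks from $B_1$ along an axis, with $N\le L/(20\ell)$. Define the transverse displacement in plane $k$ by

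$$
U(k)=\sum_{j\ge1}\sum_ij^{-2}\,U_{ji}\,\big(2^j-|k-i2^j|\big)_+ .\tag{34}
$$

Only tent functions supported in $[0,N]$ are included, and the $U_{ji}$ are independent and uniform on $[-1,1]^2$. Each component of $U$ changes by less than $4$ per step. Within plane $k$, join $\lfloor U(k-1)\rfloor$ to $\lfloor U(k)\rfloor$ by a shortest route. The resulting path is self-avoiding and thin.

Say that two paths *meet* at $k$ if $|U(k)-U'(k)|\le20$. This is necessary for them to share a block in that plane. Given $k<k'$, let $l=\min(k'-k,N-k')$. If $l\ge4$, some tent supported in $(k,N)$ has weighted height at least $cl/\ln^2l$ at $k'$. Its coefficient is independent of both paths up to $k$. Given that past, the probability of meeting at $k'$ is therefore at most $C\ln^4(2+l)/(1+l)^2$.

The sum of this bound over $k'$ is at most a constant. The number $\mathcal O$ of meetings thus satisfies $\mathbb E_{\pi\pi'}\binom{\mathcal O}j\le C^j$ for all $j$. Consequently $\mathbb E_{\pi\pi'}(1+\epsilon)^{\mathcal O}\le(1-C\epsilon)^{-1}$ for small $\epsilon$.

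It remains to average over the moduli. We have

$$
(1+\rho_B^{-1})^4\le1+C\sqrt g+C\,1_{\{B\text{ weak}\}}(1+\rho_B^{-4}).
$$

Expand the product over the thin set $\pi\cap\pi'$, and apply Cauchy–Schwarz and Eq. (31) to each term. The mean of the product is at most $(1+C\sqrt g)^{|\pi\cap\pi'|}$. Since $|\pi\cap\pi'|\le10\,\mathcal O$, we conclude that $\mathbb E\mathcal M\le1+C\sqrt g$.

Any two blocks can be joined by a bounded number of such axial segments. Equation (33) and the triangle inequality give

$$
\mathbb E\,|e^{i\vartheta_B}-e^{i\vartheta_{B'}}|^2\le C\sqrt g\qquad\text{for all }B,B'\text{ and all }L\ge L_0(g).\tag{35}
$$

We can now complete the proof. Let $\vartheta$ be the phase of one fixed block. By Eqs. (25), (31) and (35), $v_x=|v_x|e^{i\vartheta}+o(1)$ uniformly in $x$, and $|v_x|\ge c_2>0$ with probability $1-o(1)$. The volume average of $Z$ has variance $g^{-4}L^{-3}$, so

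$$
\phi_{\rm av}=e^{i\vartheta}L^{-3}\sum_x|v_x|+o(1).\tag{36}
$$

Multiply the volume average of $\partial S/\partial\bar\phi$ by the Lipschitz function $\bar\phi_{\rm av}/\max(|\phi_{\rm av}|,c_2/2)=e^{-i\vartheta}+o(1)$. Integration by parts shows that the expectation is $O(L^{-3})$. Since $K$ annihilates constants, Eq. (24) gives $\mathbb E[(\tilde s-u|v_x|^2)|v_x|]=o(1)$. Subtract $v_*=\sqrt{\tilde s/u}$ times this relation from Eq. (27):

$$
u\,\mathbb E\big[|v_x|\,(|v_x|+v_*)\,(|v_x|-v_*)^2\big]\le o(1).
$$

Because $|v_x|\ge c_2$ with probability $1-o(1)$, we get $|v_x|=v_*+o(1)$. Equation (28) now reads $\tilde s=un_0+o(1)$, which is Eq. (6). Equations (13) and (36) give Eq. (5).

Finally, $\sum_xX(x,\tau)$ is convex in $\tau$, and its two endpoint values differ by at most $1$. By Eq. (12),

$$
\sum_x\langle P_0^\dagger P_x\rangle\ge g^{-2}\big(\delta^2L^3\,\mathbb E|\phi_{\rm av}|^2-\delta\big)-\tfrac12\ge cg^2L^3 .
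$$

This is off-diagonal long-range order of the fermions in Yang's sense [22], and the theorem is proved. ∎

In conclusion, the molecular end of the generalized crossover is a property of the full many-body Hamiltonian. At fixed density and any fixed scattering length, the gas with sufficiently large negative effective range has long-range order below $T_0$ and no condensate above it. At low filling, $T_0$ tends to $0.204T_{\rm F}$ and the condensate fraction tends to $1-(T/T_0)^{3/2}$. Self-energy shifts and particle–hole fluctuations, which Ref. [3] left aside, are included to all orders. They do not change these limits, and the first correction to the Thouless relation is the $g^4$ term of Eq. (6).

Several questions remain open. The lattice cutoff is held fixed as $r_{\rm e}\to-\infty$ and is removed only afterwards, in Eq. (7), whereas Ref. [3] removes its cutoff first. We have not proved that these limits commute. We use long-range order as the criterion for superfluidity and have not computed the stiffness. The theorem also gives no rate for $T_{\rm c}-T_0$, and it does not address moderate or positive effective ranges.

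---

[1] P. Nozières and S. Schmitt-Rink, J. Low Temp. Phys. **59**, 195 (1985).

[2] Y. Ohashi and A. Griffin, Phys. Rev. Lett. **89**, 130402 (2002).

[3] H. Tajima, *Generalized Crossover in Interacting Fermions within the Low-Energy Expansion*, arXiv:1902.11081.

[4] V. Gurarie and L. Radzihovsky, Ann. Phys. **322**, 2 (2007).

[5] S. Floerchinger, M. Scherer, S. Diehl, and C. Wetterich, Phys. Rev. B **78**, 174528 (2008).

[6] H. Tajima, *Precursor of Superfluidity in a Strongly Interacting Fermi Gas with Negative Effective Range*, arXiv:1802.00919.

[7] F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[8] *Néel order at strong coupling in the half-filled Hubbard model*, arXiv:2612.23527.

[9] OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprint (October 2026), github.com/openai/math.

[10] I. Benjamini, R. Pemantle, and Y. Peres, Ann. Probab. **26**, 1198 (1998).

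[11] O. Häggström and E. Mossel, Ann. Probab. **26**, 1212 (1998).

[12] E. Abbe, L. Massoulié, A. Montanari, A. Sly, and N. Srivastava, Math. Stat. Learn. **1**, 227 (2018).

[13] C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).

[14] R. Friedberg and T. D. Lee, Phys. Rev. B **40**, 6745 (1989).

[15] P. Pieri and G. C. Strinati, Phys. Rev. B **71**, 094520 (2005).

[16] M. Salmhofer and C. Wieczerkowski, J. Stat. Phys. **99**, 557 (2000); M. Salmhofer, arXiv:0809.3517.

[17] J.-B. Bru and W. de Siqueira Pedra, arXiv:1705.11149; W. De Roeck and M. Salmhofer, arXiv:1712.00977, Appendix A.

[18] H. J. Brascamp and E. H. Lieb, J. Funct. Anal. **22**, 366 (1976).

[19] G. Da Prato and A. Debussche, Ann. Probab. **31**, 1900 (2003); A. Moinat and H. Weber, Commun. Pure Appl. Math. **73**, 2519 (2020).

[20] D. E. Amos, Math. Comp. **28**, 239 (1974).

[21] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

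[22] C. N. Yang, Rev. Mod. Phys. **34**, 694 (1962).
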